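\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bn}{\overline{\nabla}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\title{Convex surfaces minimizing the total mean curvature\\ in hyperbolic $3$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Santal\'o's problem of minimizing the total mean curvature $M$ among convex surfaces of given area $S$ in hyperbolic $3$-space. First, we prove the inequality $M^2\ge16\pi S+4S^2$, conjectured by Santal\'o, for all convex surfaces with $S\le2\pi$, with equality only for geodesic spheres. Second, we show that $2\pi$ is the exact threshold: for every larger area the inequality fails and no minimizer is smooth, and just above $2\pi$ no minimizer is rotationally symmetric. Finally, we prove the sharp linear bound $M>\frac\pi2S$ and show that the minimum equals $\frac\pi2S+2\pi^2+o(1)$ as $S\to\infty$.
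\end{abstract}

\begin{center}
{\bf AMS subject classification:} 52A55, 53C42, 49Q10, 35J60
\end{center}

\section{Introduction}
This work concerns a classical problem on convex surfaces. Some of its arguments parallel those of Mondino and Schygulla \cite{MS}, devised for Willmore-type functionals in non-compact $3$-manifolds. In \cite{MS} a pointwise curvature condition produces small test surfaces whose energy lies strictly below that of the model, and a diameter bound gives compactness. Unwanted behavior is then excluded by passing to a limit and confronting it with a sharp inequality, namely Willmore's. In Section 3 we loosely follow this scheme for the total mean curvature in the hyperbolic space $\Hy$ of curvature $-1$. Here the sharp inequality for the model was not available, so we prove it first.

By a \emph{convex body} we mean a compact convex set $K\subset\Hy$ of dimension at least two. If $\Sigma=\partial K$ is smooth, with principal curvatures $\kappa_1,\kappa_2$, we put $H=\kappa_1+\kappa_2$, $G=\kappa_1\kappa_2$ and
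$$S(K)=\int_\Sigma d\mu,\qquad M(K)=\int_\Sigma H\,d\mu .$$
Both functionals extend continuously to all convex bodies; a planar body is regarded as a two-sided surface. Geodesic balls satisfy $M=B(S)$ and planar discs satisfy $M=D(S)$, where
$$B(S)=\sqrt{16\pi S+4S^2},\qquad D(S)=\frac\pi2\sqrt{8\pi S+S^2}.$$

In analogy with Minkowski's inequality $M^2\ge16\pi S$ in $\R^3$, Santal\'o \cite{Sa1} conjectured that $M\ge B(S)$ for all convex bodies in $\Hy$. Naveira and Solanes noticed that large discs violate this, see \cite{Na,GhS}; indeed $D(S)<B(S)$ when $S>8\pi(\pi^2-8)/(16-\pi^2)\approx7.67$. \emph{Santal\'o's problem} \cite{GhS} asks for the value
$$I(S)=\inf\{M(K): K\subset\Hy\text{ a convex body},\ S(K)=S\}$$
and for the optimal bodies. Our first two results determine exactly the areas for which the conjecture is true.

\begin{thm}\label{thm:1}
If $K\subset\Hy$ is a convex body with $S(K)\le2\pi$, then
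$$M(K)^2\ge16\pi S(K)+4S(K)^2,$$
and equality holds if and only if $K$ is a geodesic ball.
\end{thm}

\begin{thm}\label{thm:2}
The infimum $I(S)$ is attained for every $S>0$. Moreover:
\begin{itemize}
\item[i)] if $S>2\pi$, then $I(S)<B(S)$ and no minimizer is bounded by a smooth surface;
\item[ii)] there are $\varepsilon_0,c,C>0$ such that, if $2\pi<S<2\pi+\varepsilon_0$, then
$$c\,(S-2\pi)^2\le B(S)-I(S)\le C\,(S-2\pi)^2$$
and no minimizer is invariant under the rotations about a geodesic.
\end{itemize}
\end{thm}

The inequality $M\ge B(S)$ was known for horospherically convex bodies, that is, when $\kappa_i\ge1$; see Ge, Wang and Wu \cite{GWW}. For general convex bodies, Gallego and Solanes \cite{GaS} proved $M>S$. The closest earlier work is that of Ghomi and Spruck \cite{GhS}, who used harmonic mean curvature flow to obtain $M^2\ge16\pi S+2S^2$, also in Cartan--Hadamard manifolds of curvature at most $-1$. To our knowledge, the value of $I(S)$ was not known for any $S>0$. In $\R^3$ the convexity assumption has recently been removed, with $|H|$ in place of $H$, see \cite{FM,LL}. Those results do not transfer to $\Hy$, where the sphere need not be optimal even among convex surfaces.

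Our last result concerns large areas. A \emph{horodisc} is the region bounded by a horocycle in a totally geodesic plane.

\begin{thm}\label{thm:3}
Every convex body in $\Hy$ satisfies $M>\frac\pi2S$, and
$$I(S)=\frac\pi2S+2\pi^2+o(1)=D(S)+o(1)\qquad\text{as }S\to\infty .$$
If $K_k$ are minimizers with $S(K_k)\to\infty$ which all contain a fixed point, then a subsequence converges locally in the Hausdorff sense to a totally geodesic plane or to a horodisc.
\end{thm}

Thus $\pi/2$ is the best constant in the linear inequality. It replaces the constants $1$ and $\sqrt2$ given by \cite{GaS} and \cite{GhS}.

\begin{rem}
Santal\'o's problem is solved here completely only for $S\le2\pi$. For $S>2\pi$ we do not identify the minimizers. In particular, we do not prove that discs are exact minimizers for large $S$.
\end{rem}

Let us comment on the proofs. The sphere of area $2\pi$ has $G=3$, and the condition $G<3$ plays the role that the condition $R>6$ on the scalar curvature has in \cite{MS}. At a point where $0<G<3$, cutting off a small cap improves a critical surface. For the lower bound we rotate the normal of $\Sigma$ by an angle $\beta$ determined by an elliptic equation, and compare a trace with a determinant. This last step is in the spirit of the transport and ABP proofs of geometric inequalities \cite{CW,Br}, and the rotation is modeled on McCann's transport maps on the sphere \cite{Mc}. The number $3$ then appears a second time, as the sharp constant in the Cusa--Huygens inequality $3\sin\beta\le\beta(2+\cos\beta)$.

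Section 2 contains the proof of Theorem \ref{thm:1}, in a quantitative form. In Section 3 we construct the test surfaces, apply the direct method and analyze limits of minimizers, which gives Theorems \ref{thm:2} and \ref{thm:3}.

\section{Proof of Theorem \ref{thm:1}}
\subsection{Geometric identities for a rotated normal}
We use the following standard facts, see \cite{Sa2,Ko}. The local Steiner formula associates to each compact convex set $K$ an area measure $\mu_K$ and a mean curvature measure $\fm_K$, with total masses $S(K)$ and $M(K)$. These measures are determined locally by $K$ and are weakly continuous under Hausdorff convergence. The functionals $S$ and $M$ are monotone under inclusion. Moreover:
\begin{itemize}
\item If $\partial K$ is smooth, then $\fm_K=H\mu_K$. An edge with exterior angle $\theta$ contributes $\theta$ times its length measure to $\fm_K$.
\item If $K$ is planar, then $\mu_K$ is twice the area measure, and $\fm_K$ is $\pi$ times the length measure of the relative boundary.
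\item If $K$ is a segment, then $\mu_K=0$ and $\fm_K$ is $2\pi$ times the length measure.
\end{itemize}

We call $K$ \emph{regular} if $\Sigma=\partial K$ is smooth and its shape operator $AX=\bn_X\nu$ is positive definite, where $\nu$ is the outer normal. Euclidean smoothing in the Klein model shows that every convex body is a limit of regular ones. These can be chosen rotationally symmetric if the body is.

Let $\Sigma$ be a smooth convex surface and $Y$ a smooth tangent field with $\beta:=|Y|<\pi$. Put
$$\sigma(\beta)=\frac{\sin\beta}{\beta},\qquad g(\beta)=1-\beta\cot\beta,\qquad \xi=\cos\beta\,\nu+\sigma(\beta)\,Y .$$
The function $g$ is increasing, satisfies $g\ge\beta^2/3$, and tends to $\infty$ as $\beta\to\pi$. Define endomorphisms of $T\Sigma$ by
$$Q=Q(Y)=\frac{g(\beta)}{\beta^2}\,\big(\beta^2\,\mathrm{Id}-Y\otimes Y\big),\qquad \cB=\nabla Y+(\mathrm{Id}-Q)A .$$
Both $\xi$ and $Q$ depend smoothly on $Y$. Where $Y\ne0$, let $e_1=Y/\beta$ and $e_2$ form an oriented orthonormal frame. Then
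\begin{equation}\label{eq:trace}
\tr\cB=\dv Y+H-\tr(QA),\qquad \tr(QA)=g(\beta)\langle Ae_2,e_2\rangle\ge0 .
\end{equation}

\begin{lem}\label{lem:id}
Where $Y\neq0$, put $f_1=-\sin\beta\,\nu+\cos\beta\,e_1$. Then
\begin{equation}\label{eq:dxi}
\bn_X\xi=\langle\cB X,e_1\rangle f_1+\sigma(\beta)\langle\cB X,e_2\rangle e_2\qquad\text{for }X\in T\Sigma .
\end{equation}
If $\Sigma$ is closed, then
\begin{equation}\label{eq:GB}
\int_\Sigma\big(\sigma(\beta)\det\cB-\cos\beta\big)\,d\mu=4\pi .
\end{equation}
\end{lem}

\begin{proof}
Let $\omega(X)=\langle\nabla_Xe_1,e_2\rangle$. Differentiating $\xi=\cos\beta\,\nu+\sin\beta\,e_1$ gives
$$\bn_X\xi=\big(d\beta(X)+\langle AX,e_1\rangle\big)f_1+\big(\sin\beta\,\omega(X)+\cos\beta\,\langle AX,e_2\rangle\big)e_2 .$$
On the other hand,
$$\cB X=\big(d\beta(X)+\langle AX,e_1\rangle\big)e_1+\big(\beta\,\omega(X)+\beta\cot\beta\,\langle AX,e_2\rangle\big)e_2 .$$
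This proves \eqref{eq:dxi}. At the zeros of $Y$ one simply has $\bn\xi=\cB$.

The oriented plane bundle $\xi^\perp$ over $\Sigma$ is deformed to $T\Sigma$ by scaling $Y$ to zero, so its Euler number is $2$. Give it the connection induced from $\Hy$. By the Gauss equation, its curvature form evaluated on $(e_1,e_2)$ is
$$\langle\overline R(e_1,e_2)e_2,f_1\rangle+\big(\langle\bn\xi,f_1\rangle\wedge\langle\bn\xi,e_2\rangle\big)(e_1,e_2)=-\cos\beta+\sigma\det\cB .$$
The same expression holds at the zeros of $Y$. Now \eqref{eq:GB} is the Gauss--Bonnet theorem for $\xi^\perp$.
\end{proof}

For $Y=0$ this is the usual formula $\int G\,d\mu=4\pi+S$. In Section 3 we need the case in which $\xi$ is the gradient of a distance function. Put
$$f(\beta)=\cos\beta+\frac{\beta}{\sin\beta}.$$

\begin{lem}\label{lem:dist}
Let $u$ be a smooth function near an open subset of $\Sigma$, with $|\bn u|=1$, $\langle\bn u,\nu\rangle>0$ and $\bn^2u=\tau\,(\langle\cdot,\cdot\rangle-du^2)$ for some function $\tau$. Let $\beta<\pi/2$ be the angle between $\nu$ and $\bn u$, and let $Y=\nabla u/\sigma(\beta)$. Then
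\begin{equation}\label{eq:dist}
H+\dv Y=\tau f(\beta)+\tr(QA).
\end{equation}
Moreover, $f(\beta)\ge\frac\pi2+c\cos^2\beta$ on $[0,\frac\pi2]$ for some $c>0$.
\end{lem}

\begin{proof}
We have $\xi=\bn u$, so \eqref{eq:dxi} gives $\langle\cB e_1,e_1\rangle=\tau\cos\beta$ and $\langle\cB e_2,e_2\rangle=\tau/\sigma$. Hence $\tr\cB=\tau f(\beta)$, also at the zeros of $Y$, and \eqref{eq:dist} follows from \eqref{eq:trace}. The last claim follows from $f(\frac\pi2)=\frac\pi2$ and
$$f'(\beta)=-\frac{\cos\beta\,(\beta-\sin\beta\cos\beta)}{\sin^2\beta}.\qedhere$$
\end{proof}

\subsection{A priori estimates for an auxiliary equation}
We now choose $Y$ so that $\cB$ has constant trace and real eigenvalues.

\begin{pro}\label{pro:pde}
Let $K$ be regular. Then there are $\psi\in C^\infty(\Sigma)$ and a constant $m\ge0$ such that $Y=A^{-1}\nabla\psi$ satisfies
$$|Y|<\pi,\qquad\tr\cB=m,\qquad\det\cB\le m^2/4 .$$
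If $K$ is rotationally symmetric, so is $\psi$.
\end{pro}

\begin{proof}
Let $Y=A^{-1}\nabla\psi$. Differentiating $AY=\nabla\psi$ and using the Codazzi equation gives $A\circ\nabla Y=\nabla^2\psi-\nabla_YA$, which is symmetric. Hence
$$\nabla Y=\cS A\quad\text{with $\cS$ symmetric},\qquad \cB=(\cS+\mathrm{Id}-Q)A .$$
As the product of a symmetric and a positive definite endomorphism, $\cB$ has real eigenvalues. Therefore $\det\cB\le(\tr\cB)^2/4$.

It remains to solve, for $s=1$, the problem
\begin{equation}\label{eq:pde}
\dv(A^{-1}\nabla\psi)+sH-\tr\big(Q(Y)A\big)=m,\qquad\int_\Sigma\psi\,d\mu=0,\qquad\max|Y|<\pi ,
\end{equation}
in the unknowns $(\psi,m)\in C^{2,\alpha}\times\R$. We use the continuity method in $s\in[0,1]$; see \cite{GT} for the linear theory. Solutions are smooth, and $(0,0)$ is a solution for $s=0$.

\emph{Openness and uniqueness.} The linearized operator has the form
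$$(\varphi,a)\mapsto\dv(A^{-1}\nabla\varphi)+\langle V,\nabla\varphi\rangle-a,\qquad \int_\Sigma\varphi\,d\mu=0,$$
for some vector field $V$, and it has index zero. If $(\varphi,a)$ lies in the kernel, then evaluating at the extrema of $\varphi$ gives $a=0$, and the strong maximum principle gives $\varphi=0$. So the set of solvable $s$ is open. The difference of two solutions of \eqref{eq:pde} solves an equation of the same form. Hence solutions are unique, which implies the assertion on symmetry.

\emph{Closedness.} At the extrema of $\psi$ we have $Q=0$, whence $0\le m\le\max H$. We claim that $|Y|\le\beta_0<\pi$ uniformly in $s$. In this proof, $c$ and $C$ denote positive constants depending only on $\Sigma$.

Put $w=|Y|^2/2$ and $Z=A^{-1}Y$. Then $A^{-1}\nabla w=\cS Y=\nabla_ZY$. Commuting derivatives, we get
$$\dv(A^{-1}\nabla w)=Z(\dv Y)+\tr(\nabla Y\circ\nabla Z)+(G-1)\langle Y,Z\rangle .$$
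Since $|Y|<\pi$, we have $\nabla Z=A^{-1}\cS A+O(1)$, and so
$$\tr(\nabla Y\circ\nabla Z)\ge\tr(\cS^2A)-C|\cS|\ge c|\cS|^2-C .$$
At a maximum point of $w$ we have $\nabla_ZY=0$, hence $\nabla_Z(Q(Y))=0$. Differentiating \eqref{eq:pde} at this point gives
$$Z(\dv Y)=-s\,Z(H)+\tr(Q\nabla_ZA)\ge-C(1+g),\qquad g=g(|Y|).$$
Since $\dv(A^{-1}\nabla w)\le0$ there, we obtain $|\cS|^2\le C(1+g)$. On the other hand, \eqref{eq:pde} itself gives
$$C|\cS|\ge\tr(\cS A)=m-sH+\tr(QA)\ge cg-C .$$
Thus $g\le C$ at the maximum point of $|Y|$, which proves the claim.

It follows that $\dv(A^{-1}\nabla\psi)$ is uniformly bounded. The $L^p$ and Schauder estimates then bound $\psi$ in $C^{3,\alpha}$, so the set of solvable $s$ is closed.
\end{proof}

\subsection{The sharp inequality and its equality case}

\begin{pro}\label{pro:quant}
For every compact interval $J\subset(0,4\pi)$ there are $c,C>0$ with the following property. Let $K$ be regular, with $S\in J$ and $M\le B(S)+1$, and let $Y$ be given by Proposition \ref{pro:pde}. Then
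\begin{equation}\label{eq:quant}
M-B(S)\ge\int_\Sigma\Big(\tr(QA)+c\,\beta^4-C\,(S-2\pi)_+\,\beta^2\Big)\,d\mu .
\end{equation}
Consequently, after enlarging $C$, every convex body with $S$ in the interior of $J$ satisfies
\begin{equation}\label{eq:lower}
M\ge B(S)-C\,(S-2\pi)_+^2 .
\end{equation}
\end{pro}

\begin{proof}
Put $\kappa=m/2$ and $\kappa_0=\sqrt{1+4\pi/S}$, so that $B(S)=2\kappa_0S$. By \eqref{eq:trace}, \eqref{eq:GB} and Proposition \ref{pro:pde},
\begin{equation}\label{eq:two}
M=2\kappa S+\int_\Sigma\tr(QA)\,d\mu,\qquad(\kappa_0^2-1)S=4\pi\le\int_\Sigma(\kappa^2\sigma-\cos\beta)\,d\mu .
\end{equation}
With $\chi(\beta)=2+\cos\beta-3\sigma(\beta)$, the second relation can be rewritten as
\begin{equation}\label{eq:chi}
(\kappa^2-\kappa_0^2)\int_\Sigma\sigma\,d\mu\ge\int_\Sigma\Big(\chi+(\kappa_0^2-3)(1-\sigma)\Big)\,d\mu .
\end{equation}
We have $\chi>0$ on $(0,\pi]$, because
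$$\frac{d}{d\beta}\Big(\beta-\frac{3\sin\beta}{2+\cos\beta}\Big)=\frac{(1-\cos\beta)^2}{(2+\cos\beta)^2}.$$
Since $\chi=\beta^4/60+O(\beta^6)$, it follows that $\chi\ge c\beta^4$ on $[0,\pi]$. Furthermore, $0\le1-\sigma\le\beta^2/6$ and $\kappa_0^2-3=-2(S-2\pi)/S$.

By \eqref{eq:two} we have $\kappa\le M/(2S)\le C$ and $\kappa^2\int\sigma\,d\mu\ge4\pi-S$. Hence the number
$$\Lambda=\frac{2S}{(\kappa+\kappa_0)\int\sigma\,d\mu}$$
lies between two positive constants depending only on $J$. Multiplying \eqref{eq:chi} by $\Lambda$ turns its left-hand side into $2S(\kappa-\kappa_0)$. Together with \eqref{eq:two} this gives \eqref{eq:quant}.

Minimizing the integrand of \eqref{eq:quant} over $\beta$ gives \eqref{eq:lower} for regular bodies; the case $M>B(S)+1$ is trivial. The general case follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The inequality is contained in \eqref{eq:lower}, and balls give equality.

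Suppose that $S\le2\pi$ and $M=B(S)$, and take regular bodies $K_k\to K$. By \eqref{eq:quant} and Young's inequality,
$$\int\beta_k^4\,d\mu_k\to0,\qquad\int\tr(Q_kA_k)\,d\mu_k\to0 .$$
Then \eqref{eq:two} gives $m_k\to2\kappa_0$. For every smooth function $\varphi$ on $\Hy$, \eqref{eq:trace} yields
$$\int\varphi H_k\,d\mu_k=\int\Big(m_k\varphi+\varphi\tr(Q_kA_k)+\langle\nabla\varphi,Y_k\rangle\Big)d\mu_k\longrightarrow2\kappa_0\int\varphi\,d\mu_K .$$
Thus $\fm_K=2\kappa_0\,\mu_K$. In particular, $K$ is not planar.

In the Klein model, $\partial K$ and $\partial K_k$ are locally graphs of convex functions $v$ and $v_k$. The gradients of the $v_k$ are bounded and converge almost everywhere. Passing to the limit in the first variation formula
\begin{equation}\label{eq:fv}
\int\dv_{\Sigma_k}X\,d\mu_k=\int H_k\langle X,\nu_k\rangle\,d\mu_k,
\end{equation}
we find that $v$ is a Lipschitz weak solution of the mean curvature equation with bounded right-hand side. Hence $v\in C^1$, and convexity implies $v_k\to v$ in $C^1_{\rm loc}$. Now \eqref{eq:fv} shows that $\partial K$ has weak mean curvature $2\kappa_0$, so it is smooth.

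Finally, $G\le H^2/4=\kappa_0^2$, while $\int G\,d\mu=4\pi+S=\kappa_0^2S$. So $\partial K$ is totally umbilic, and therefore a geodesic sphere.
\end{proof}

\section{Proof of Theorem \ref{thm:2} and Theorem \ref{thm:3}}
\subsection{A priori estimates for a minimizing sequence}

\begin{pro}\label{pro:exist}
A sequence of convex bodies with $M$ bounded and $S\to S_0>0$ subconverges, after applying isometries, to a convex body of area $S_0$. In particular, $I(S)$ is attained.
\end{pro}

\begin{proof}
Comparison with a segment gives $2\pi\diam K\le M(K)$. After applying isometries, the bodies therefore lie in a fixed ball, and Blaschke's selection theorem applies. The limit has area $S_0>0$, so it does not collapse to a segment or a point.
\end{proof}

The test surfaces are obtained by cutting off small caps.

\begin{lem}\label{lem:cap}
Let $\partial K$ be smooth near a point $p$ with $A(p)>0$. Cut $K$ by the plane orthogonal to the inner normal geodesic at distance $\delta$ from $p$, and discard the part containing $p$. Let $\Delta S$ and $\Delta M$ be the amounts by which $S$ and $M$ decrease. Then, with $H$ and $G$ evaluated at $p$ and $\lambda=(2G+2)/H$,
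$$\Delta S=O(\delta^2),\qquad\Delta M-\lambda\,\Delta S=\Big(1-\frac G3\Big)\frac{\pi\delta^2}{\sqrt G}+o(\delta^2).$$
For geodesic balls the error term is $O(\delta^3)$, locally uniformly in the radius.
\end{lem}

\begin{proof}
Let $z$ be the signed distance from the plane, with $z(p)=\delta$, and let $U=\partial K\cap\{z>0\}$. Apply Lemma \ref{lem:dist} with $u=z$ and $\tau=\tanh z$.

The new face has $H=0$, and the new edge $\partial U$ has exterior angle $\beta$. Along $\partial U$, the field $Y$ equals $\beta$ times the inner conormal of $U$. The projection onto the plane has Jacobian $\cos\beta/\cosh^2z$. Therefore
\begin{align*}
\Delta M&=\int_UH\,d\mu-\int_{\partial U}\beta=\int_U\big(f(\beta)\tanh z+\tr(QA)\big)\,d\mu,\\
\Delta S&=\int_U\Big(1-\frac{\cos\beta}{\cosh^2z}\Big)\,d\mu .
\end{align*}
Use normal coordinates $y$ on the plane, adapted to the principal directions at $p$. On $U$ we have $|y|\le C\sqrt\delta$ and, up to errors $O(\delta^{3/2})$,
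\begin{gather*}
z=z_0:=\delta-\tfrac12(\kappa_1y_1^2+\kappa_2y_2^2),\qquad\beta^2=\kappa_1^2y_1^2+\kappa_2^2y_2^2,\\
\tr(QA)=\tfrac G3(\kappa_1y_1^2+\kappa_2y_2^2).
\end{gather*}
Integration by parts over $\{z_0>0\}$ gives
$$\int\kappa_iy_i^2\,dy=\int z_0\,dy=\frac{\pi\delta^2}{\sqrt G}=:V\qquad(i=1,2).$$
Since $f(0)=2$, we obtain
$$\Delta M=\Big(2+\frac{2G}3\Big)V+o(\delta^2),\qquad\Delta S=\frac H2\,V+o(\delta^2),$$
and the formula follows. For a ball, all integrands are smooth functions of $(y,\delta)$ and are even in $y$. The pointwise errors are then $O(\delta^2)$, which gives the last assertion.
\end{proof}

\begin{pro}\label{pro:test}
There is $c>0$ such that $I(2\pi+\varepsilon)\le B(2\pi+\varepsilon)-c\,\varepsilon^2$ for all small $\varepsilon>0$.
\end{pro}

\begin{proof}
Let $S=2\pi+\varepsilon$ and $\delta=\delta_0\varepsilon$, where $\delta_0>0$ will be chosen small. Caps of depth $\delta$ have diameter $O(\sqrt\delta)$. So from a ball of area $S'\in[2\pi,3\pi]$ we can cut $N=\lfloor c_1/\delta\rfloor$ pairwise disjoint caps, where $c_1>0$ is a fixed constant.

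The resulting convex body $K$ has area $S'-N\Delta S=S'-O(\delta)$. By continuity we can choose $S'\in(S,3\pi)$ so that this area equals $S$. On the sphere of area $S'$ we have
$$G=1+\frac{4\pi}{S'}\le3-c\,\varepsilon,\qquad\lambda=\frac{2G+2}{H}=B'(S').$$
Taylor's formula for $B$ and Lemma \ref{lem:cap} give
$$M(K)-B(S)=-N(\Delta M-\lambda\Delta S)+O\big((N\Delta S)^2\big)\le-c\,\varepsilon\delta+C\delta^2,$$
with $c$ and $C$ independent of $\delta_0$. It suffices to take $\delta_0=c/(2C)$.
\end{proof}

\subsection{Regularity and symmetry of minimizers}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Existence was shown in Proposition \ref{pro:exist}.

\emph{Proof of i).} Suppose that a minimizer $K$ with $S>2\pi$ has smooth boundary. The mean value of $G$ is $1+4\pi/S$, which lies in $(0,3)$. By continuity there is a point $p$ with $0<G(p)<3$, and so $A>0$ near $p$.

Small normal variations $\varphi\nu$ supported near $p$ preserve convexity. The first variations of $S$ and $M$ are $\int H\varphi\,d\mu$ and $\int(2G+2)\varphi\,d\mu$. Hence $2G+2=\lambda H$ near $p$ for some constant $\lambda$.

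Fix one such $\varphi$, vanishing in a neighborhood of $p$, with $\int H\varphi\,d\mu\ne0$. Cut off a cap of depth $\delta$ at $p$, and restore the area by varying in the direction $\varphi$. By Lemma \ref{lem:cap}, the total change of $M$ is
$$-\Delta M+\lambda\,\Delta S+O\big((\Delta S)^2\big),$$
which is negative for small $\delta$. This is a contradiction. In particular, the ball is not a minimizer, so $I(S)<B(S)$.

\emph{Proof of ii).} The two bounds are Proposition \ref{pro:test} and \eqref{eq:lower}. Suppose that there are rotationally symmetric minimizers of areas $2\pi+\varepsilon_k$ with $\varepsilon_k\downarrow0$. By Proposition \ref{pro:exist} and the equality case of Theorem \ref{thm:1}, after applying isometries and passing to a subsequence they converge to the ball of area $2\pi$. Their axes converge to a geodesic through its center.

Approximating closely enough, we obtain regular, rotationally symmetric bodies $K_k$ with the same limit and with
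\begin{equation}\label{eq:gap}
(S(K_k)-2\pi)_+\le2\varepsilon_k,\qquad M(K_k)-B(S(K_k))\le-c_2\,\varepsilon_k^2,
\end{equation}
where $c_2>0$ is fixed.

The function $\psi$ of Proposition \ref{pro:pde} is rotationally symmetric. So $Y$ is tangent to the meridians, and $e_2$ is tangent to the parallels. If $r$ denotes the distance from the axis, then
$$\langle Ae_2,e_2\rangle=\coth r\,\langle\nu,\bn r\rangle .$$
Fix a small $r_0>0$. The normals of $K_k$ converge uniformly to those of the ball, so the right-hand side converges uniformly to $\sqrt3$ on $\{r\ge r_0\}$. For large $k$ we therefore have $\tr(QA)\ge\beta^2/3$ on this set, and the integrand in \eqref{eq:quant} is nonnegative there.

On $\{r<r_0\}$ the integrand is at least $-C\varepsilon_k^2$. For large $k$, this set has area at most $Cr_0^2$. Thus
$$M(K_k)-B(S(K_k))\ge-Cr_0^2\,\varepsilon_k^2,$$
with $C$ independent of $r_0$. For small $r_0$ this contradicts \eqref{eq:gap}.
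\end{proof}

\subsection{Minimizers of large area}
Let $K$ be regular, let $o$ be an interior point of $K$, and let $\rho=d(o,\cdot)$. Apply Lemma \ref{lem:dist} with $u=\rho$ and $\tau=\coth\rho$. It gives
\begin{equation}\label{eq:eta}
(H+\dv Y)\,\mu=\frac\pi2\,\mu+\eta,\qquad\eta\ge\Big(\frac\pi2(\coth\rho-1)+c\cos^2\beta\Big)\mu,
\end{equation}
where the first identity defines the measure $\eta$. For every choice of $o$, its total mass is $M-\frac\pi2S$.

In particular, $M\ge\frac\pi2\coth(\diam K)\,S$. By approximation this holds for all convex bodies, and so
\begin{equation}\label{eq:lin}
M>\frac\pi2S .
\end{equation}

\begin{lem}\label{lem:limit}
Let $K_k$ be regular bodies containing a fixed point $x$, with $M-\frac\pi2S$ bounded. Let $o_k$ be interior points of $K_k$ with $d(o_k,x)\to\infty$. Suppose that the corresponding measures $\eta_k$ tend to zero on compact sets. Then a subsequence of $K_k$ converges locally to a totally geodesic plane or to a horodisc.
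\end{lem}

\begin{proof}
We first bound the inradius. Suppose that a regular body contains the ball of radius $R$ about a point $o$. Then all its tangent planes have distance at least $R$ from $o$, so $\cos\beta\ge\sinh R/\sinh\rho$. Also $\cos\beta\,d\mu=\sinh^2\rho\,d\omega$, where $d\omega$ is the solid angle at $o$. Hence \eqref{eq:eta} gives
$$M-\frac\pi2S\ge c\int\cos^2\beta\,d\mu\ge4\pi c\sinh^2R .$$
So the inradii of the $K_k$ are bounded.

Along a subsequence, $K_k$ converges locally to a closed convex set $K_\infty$. We may also assume that $o_k$ converges to an ideal point, and that $\rho_k-\rho_k(x)$ converges smoothly on compact sets to a Busemann function $b$ of that point. The set $K_\infty$ contains the ray from $x$ to the ideal point. Let $\mu_\infty$ and $\fm_\infty$ be its area and mean curvature measures.

By \eqref{eq:eta}, $\int\cos^2\beta_k\,d\mu_k\to0$ on compact sets. Moreover, $|Y_k-\frac\pi2\bn\rho_k|\le C\cos\beta_k$. Testing \eqref{eq:eta} with $\varphi\in C_c^\infty(\Hy)$ and passing to the limit, we obtain
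\begin{equation}\label{eq:limit}
\int\varphi\,d\fm_\infty=\frac\pi2\int\big(\varphi+\langle\bn\varphi,\bn b\rangle\big)\,d\mu_\infty .
\end{equation}
We distinguish three cases.

\emph{Dimension three.} The divergence theorem gives
$$\int_{K_\infty}\overline{\dv}(\varphi\,\bn b)=\lim_{k\to\infty}\int\varphi\cos\beta_k\,d\mu_k=0 .$$
So $K_\infty$ is invariant under the flow of $\bn b$. In the half-space model with the ideal point at infinity, it is a vertical cylinder with non-empty interior. Such a cylinder contains balls of every radius, contradicting the bound on the inradii.

\emph{Dimension one.} Here $\mu_\infty=0$ and $\fm_\infty\ne0$, contradicting \eqref{eq:limit}.

\emph{Dimension two.} Now $K_\infty$ lies in a plane $\Pi$ to which $\bn b$ is tangent, and $\Delta_\Pi b=1$. Let $\Gamma$ be the relative boundary of $K_\infty$ and $n$ its outer normal in $\Pi$. Then \eqref{eq:limit} reads
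$$\pi\int_\Gamma\varphi=\pi\int_\Gamma\varphi\,\langle\bn b,n\rangle .$$
Thus $n=\bn b$ almost everywhere on $\Gamma$, and each component of $\Gamma$ is a level curve of $b$. By convexity, $K_\infty$ is either $\Pi$ or a horodisc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The linear inequality is \eqref{eq:lin}. Discs give the upper bound $I(S)\le D(S)<\frac\pi2S+2\pi^2$.

Take minimizers whose areas tend to infinity. Replace them by regular bodies $K_k$ containing them, in such a way that the Hausdorff distances and the changes of $S$ and $M$ tend to zero. Then
\begin{equation}\label{eq:up}
\limsup_{k\to\infty}\Big(M(K_k)-\frac\pi2S(K_k)\Big)\le2\pi^2 .
\end{equation}

First choose interior points $o_k$ arbitrarily. Since $\diam K_k\to\infty$, there are $N_k,R_k\to\infty$ such that we can find $N_k$ disjoint balls of radius $R_k$, centered in $K_k$ and not containing $o_k$. One of these balls has $\eta_k$-measure at most $C/N_k$. By Lemma \ref{lem:limit}, a subsequence of the $K_k$, seen from the center of that ball, converges to a plane or a horodisc.

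Both of these sets contain discs of arbitrarily large radius. By a diagonal argument we can therefore choose new interior points $o_k$ such that $K_k$, seen from $o_k$, converges to a plane. From now on $\eta_k$ refers to these new points. The limiting area measure is twice that of the plane, so \eqref{eq:eta} gives, for every $R>0$,
$$\liminf_{k\to\infty}\eta_k\big(\{\rho_k<R\}\big)\ge\frac\pi2\cdot2\int_0^R(\coth\rho-1)\,2\pi\sinh\rho\,d\rho=2\pi^2(1-e^{-R}).$$
Together with \eqref{eq:up}, this shows that $M(K_k)-\frac\pi2S(K_k)\to2\pi^2$ along the subsequence. Since the original sequence was arbitrary, the expansion of $I(S)$ follows.

The same two estimates give
\begin{equation}\label{eq:tail}
\limsup_{k\to\infty}\eta_k\big(\{\rho_k\ge R\}\big)\le2\pi^2e^{-R}.
\end{equation}
Finally, suppose that all the minimizers contain a point $x$. If $d(o_k,x)$ stays bounded along a subsequence, then the limit is a plane by the choice of $o_k$. Otherwise $d(o_k,x)\to\infty$. Then \eqref{eq:tail} shows that $\eta_k\to0$ on compact sets, and Lemma \ref{lem:limit} completes the proof.
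\end{proof}

\end{document}
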